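\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}
\newtheorem*{teoS}{Gaussian Selection Principle}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\de}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\difsim}{\bigtriangleup}
\newcommand{\defP}{\delta P}
\newcommand{\dLS}{\delta_{LS}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\dist}{\mathrm{dist}}

\title[The Quantitative Isoperimetric Inequality in High Dimension]{The Best Constant for the Quantitative\\ Isoperimetric Inequality in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic behaviour of the best constant $C_n$ in the sharp quantitative isoperimetric inequality in $\R^n$. The sequence $nC_n$ converges to the best dimension-free constant $\kappa$ for the $L^1$ stability of the Gaussian logarithmic Sobolev inequality, and $1/52\le\kappa<0.49$. The method combines a penalization argument with the geometry of parallel sets. It also gives the least deficit compatible with any given asymmetry, up to an absolute factor in an exponent, and the optimal dimensional dependence in the strong form of the inequality.
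\end{abstract}

\maketitle

\section{Introduction}

For a Borel set $E\subset\R^n$, $n\ge2$, with $0<|E|<\infty$, let $B_E$ be the ball of the same volume centered at the origin. The \emph{isoperimetric deficit} and the \emph{Fraenkel asymmetry} of $E$ are
\[
\defP(E)=\frac{P(E)}{P(B_E)}-1,\qquad \alpha(E)=\min_{z\in\R^n}\frac{|E\difsim(z+B_E)|}{|E|}\in[0,2).
\]
The sharp quantitative isoperimetric inequality says that
\begin{equation}\label{QII}
C_n:=\inf\Big\{\frac{\defP(E)}{\alpha(E)^2}:\ E\subset\R^n,\ \alpha(E)>0\Big\}>0\qquad\text{for every }n\ge2.
\end{equation}

After the work of Fuglede \cite{Fug} and Hall \cite{Hall}, it was proved by Fusco, Maggi and Pratelli \cite{FMP}. Cicalese and Leonardi \cite{CL12} derived it from their Selection Principle, which replaces a sequence of sets by regular minimizers of penalized problems. They also studied $Q(B)$, the lower limit of the quotient in \eqref{QII} as $\alpha(E)\to0$, and computed it in the plane. Fusco and Julin \cite{FJ} then showed that the deficit controls the oscillation of the normal, and Hensel and Laux \cite{HL} have recently given a proof by calibrations.

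Much less is known about the size of $C_n$. In the plane the infimum is attained by a set which is not a disk, and its value is the object of a conjecture \cite{CL13,BCH}. In general dimension, the best lower bound we know of for arbitrary sets is due to Figalli, Maggi and Pratelli \cite{FiMP}. It reads
\[
\alpha(E)\le \frac{181\,n^7}{(2-2^{1-1/n})^{3/2}}\sqrt{\defP(E)},
\]
so that $C_n\ge c\,n^{-17}$. Better exponents for convex sets are due to Segal \cite{Segal} and to Kolesnikov and Milman \cite{KM}. For the Sobolev inequality with exponent $2$, the optimal order in the dimension was found by Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}, who deduced a dimension-free stability estimate for the logarithmic Sobolev inequality.

In this paper we show that $C_n$ is of order $1/n$, and we identify the leading coefficient. Let $\gamma$ be the standard Gaussian density on $\R^d$ and $\gamma_a=\gamma(\cdot-a)$. For a probability density $\mu$ set
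\[
\dLS(\mu)=\frac12\int\Big|\nabla\log\frac\mu\gamma\Big|^2\mu-\int\mu\log\frac\mu\gamma,\qquad \alpha_G(\mu)=\inf_{a\in\R^d}\|\mu-\gamma_a\|_{L^1}.
\]
We call $\mu=e^{-V}$ \emph{admissible} if $V$ is locally Lipschitz and, for some $A>0$, $|\nabla V|\le A(1+|x|)$ and $V\ge|x|^2/A-A$. We define
\[
\kappa=\inf\Big\{\frac{\dLS(\mu)}{\alpha_G(\mu)^2}:\ d\ge1,\ \mu\text{ admissible on }\R^d,\ \alpha_G(\mu)>0\Big\}.
\]

\begin{teo}[The best constant]\label{teo:A}
One has
\[
\lim_{n\to\infty}nC_n=\kappa,\qquad \frac1{52}\le\kappa<0.49 .
\]
In particular, $\defP(E)\ge\frac cn\,\alpha(E)^2$ for all $n\geq 2$ and all $E$, with an absolute constant $c>0$.
\end{teo}

Since $\alpha<2$, a quadratic estimate says nothing when $n\,\defP(E)$ is large. The next theorem covers the whole range of the asymmetry.

\begin{teo}[The whole range]\label{teo:B}
There is an absolute constant $C$ such that, for all $n\ge2$ and all $E$,
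\begin{equation}\label{whole}
1-\frac{\alpha(E)^2}4\ \ge\ \big(1+\defP(E)\big)^{-Cn}.
\end{equation}
Conversely, there is an absolute $c>0$ such that, for all $n\ge2$ and $a\in(0,2)$, some set $E$ satisfies $\alpha(E)\ge a$ and $1-a^2/4\le(1+\defP(E))^{-cn}$.
\end{teo}

We also obtain the optimal dimensional dependence in the inequality of \cite{FJ}.

\begin{teo}[The strong form]\label{teo:C}
There is an absolute constant $C$ such that, for all $n\ge2$ and all sets $E$ of finite perimeter with outer normal $\nu$,
\[
\inf_{z\in\R^n}\frac1{P(B_E)}\int_{\de^*E}\Big|\nu(x)-\frac{x-z}{|x-z|}\Big|^2d\mathcal H^{n-1}\le C\,n\,\defP(E).
\]
The factor $n$ cannot be replaced by $o(n)$.
\end{teo}

We further show that, for large $n$, $C_n<Q(B)$ and the infimum in \eqref{QII} is attained (Corollary \ref{cor}). We do not find the numerical value of $\kappa$, nor that of $C_n$ for a fixed $n$, and we do not evaluate the absolute constants $c$ and $C$. The link between sets and densities is the following result.

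\begin{teoS}\
\begin{itemize}
\item[(i)] Given $D_0,\eta>0$, there is $n_0$ with the following property. If $n\ge n_0$ and $E\subset\R^n$ has $n\,\defP(E)\le D_0$, then some admissible $\mu$ on $\R^n$ satisfies
\[
\dLS(\mu)\le n\,\defP(E)+\eta,\qquad \alpha_G(\mu)\ge\alpha(E)-\eta .
\]
\item[(ii)] For every admissible $\mu$ there are sets $E_n\subset\R^n$ such that
\[
\limsup_n n\,\defP(E_n)\le\dLS(\mu),\qquad \liminf_n\alpha(E_n)\ge\alpha_G(\mu).
\]
\end{itemize}
\end{teoS}

We end with an outline of the proofs and of their sources. Part (ii) is a form of the known passage from isoperimetry to the logarithmic Sobolev inequality in large dimension \cite{Beck}. For part (i), proved in Section \ref{sect:sel}, we use a penalization in the spirit of \cite{CL12,AFM} to replace $E$ by a set $F$ with pinched mean curvature. Then $\mu$ is a Gaussian function of the distance from $F$, and we estimate it with the Heintze--Karcher \cite{HK} and Brunn--Minkowski inequalities.

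The positivity of $\kappa$ follows from \cite{DEFFL}. In Section \ref{sect:LS} we give a different proof, which yields the constant $1/52$ and an estimate for large deficits. It starts from a representation of $\dLS$ of the kind used in \cite{LNP,ELS}, and conditions on a noisy observation, as in stochastic localization \cite{Eldan,EM}.

The errors in (i) are additive, so small asymmetries need a separate estimate, which we prove in Section \ref{sect:Fug}. There we borrow from \cite{DEFFL} the idea of splitting a perturbation according to its size, and of treating the large part by the very inequality under study. In fixed dimension, estimates of Fuglede type for sets of finite perimeter are obtained by slicing in \cite{HL}. The three theorems are deduced in Section \ref{sect:app}.

\section{Notation and preliminaries}

We write $B(z,r)$ for open balls, $B=B(0,1)$, $\omega_n=|B|$, and $\sigma$ for the uniform probability on $\de B$. The letters $c,C$ and the symbol $O(\cdot)$ refer to absolute constants, which may change from line to line. Volume and area are normalized by
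\[
dm=\omega_n^{-1}dx,\qquad dp=\omega_n^{-1}d\mathcal H^{n-1},\qquad p(E)=\omega_n^{-1}P(E),
\]
and $p(E;U)$ is the normalized perimeter in $U$. The isoperimetric and Brunn--Minkowski inequalities read
\[
p(E)\ge n\,m(E)^{1-1/n},\qquad m(E+tB)\ge(m(E)^{1/n}+t)^n.
\]
When $m(E)=1$, which we can always arrange by scaling, we set
\[
D(E)=p(E)-n=n\,\defP(E),
\]
and we note that $1-\alpha(E)/2=\max_zm(E\cap B(z,1))$.

Following \cite{FJ}, we define the \emph{oscillation} $\beta(E)=\inf_z\beta(E,z)$, where by the divergence theorem
\begin{equation}\label{beta}
\beta(E,z):=\int_{\de^*E}\Big(1-\nu\cdot\frac{x-z}{|x-z|}\Big)dp=p(E)-(n-1)\int_E\frac{dm}{|x-z|}.
\end{equation}
The main result of \cite{FJ} implies that $\beta(E)\le C(n)D(E)$ when $m(E)=1$.

A set of finite perimeter with $m(E)=1$ can be approximated, in $L^1$ and in perimeter, by smooth bounded open sets of the same volume. Along such a sequence $D$, $\alpha$ and $\beta$ converge. Hence, in all the estimates below, \emph{we may assume that the given set $E$ is smooth, bounded and open}.

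Suppose that $F$ has finite measure and that $P(F)\le P(A)+\Lambda|F\difsim A|$ whenever $F\difsim A$ is compactly contained in a ball of a fixed small radius. We recall some consequences of the regularity theory \cite{Giusti,Maggi}. The set $F$ can be taken open and bounded, with $|\de F|=0$, and $\de^*F$ is a $C^{1,1/4}$ hypersurface, relatively open in $\de F$. This hypersurface is smooth if its weak mean curvature is the restriction of a smooth function. Finally, a point of $\de F$ touched by a ball from either side belongs to $\de^*F$, because a minimizing cone contained in a half-space is a half-space.

We call $F$ \emph{regular} if it has all these properties, including the smoothness of $\de^*F$. We denote by $H$ the sum of the principal curvatures, so that $H=n-1$ on $\de B$. For almost every $x\notin\overline F$ there is a unique nearest point $\pi(x)\in\de F$. The next lemma is the classical estimate of \cite{HK}.

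\begin{lemma}\label{lemma:HK}
Let $F$ be regular. For every Borel set $U$ and every Borel function $f\ge0$,
\begin{equation}\label{HKout}
\int_{\{x\notin\overline F:\ \pi(x)\in U\}}f(\dist(x,F))\,dm\le\int_{\de^*F\cap U}\int_0^\infty f(t)\Big(1+\frac{tH}{n-1}\Big)_+^{n-1}dt\,dp.
\end{equation}
If moreover $H>0$, then $m(F)\le\frac{n-1}n\int_{\de^*F}H^{-1}dp$.
\end{lemma}

\begin{proof}
Every $x\notin\de F$ has the form $x'\pm t\nu(x')$, where $x'$ is a nearest point of $\de F$, and $x'\in\de^*F$ by regularity. At such a pair $(x',t)$ the Jacobian of the normal map is $\prod_i(1\pm t\kappa_i)$, where the $\kappa_i$ are the principal curvatures. All the factors are non-negative, so the product is at most $(1\pm tH/(n-1))_+^{n-1}$. Both claims follow from the area formula.
\end{proof}

For densities on $\R^d$ we write
\[
h(\mu)=-\int\mu\log\mu,\qquad J(\mu)=\int|\nabla\log\mu|^2\mu,\qquad \KL(\mu|\mu')=\int\mu\log\frac\mu{\mu'},
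\]
and we denote mutual information by $I$. If $J(\mu)$ and the second moment of $\mu$ are finite, then for every $a\in\R^d$
\begin{equation}\label{LS}
\dLS(\mu)=\frac{J(\mu)-d}2+h(\mu)-\frac d2\log(2\pi e)=\frac12\int\Big|\nabla\log\frac\mu{\gamma_a}\Big|^2\mu-\KL(\mu|\gamma_a)\ge0 .
\end{equation}
The equalities are integrations by parts, and the inequality is the logarithmic Sobolev inequality \cite{Gross}. We also use Pinsker's inequality $\|\mu-\mu'\|_{L^1}^2\le2\KL(\mu|\mu')$. Finally, if $X$ has density $\mu$, $G$ is an independent standard Gaussian vector and $\mu^s$ is the density of $X+\sqrt sG$, then de Bruijn's identity \cite{Barron} states that $h(\mu^s)=h(\mu)+\frac12\int_0^sJ(\mu^u)\,du$.

\section{Stability of the logarithmic Sobolev inequality}\label{sect:LS}

In this section $\mu=e^{-V}$ is admissible, $\delta=\dLS(\mu)$, and $v(x)=x-\nabla V(x)$. Note that $v\equiv a$ when $\mu=\gamma_a$.

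\begin{teo}\label{teo:LS}\
\begin{itemize}
\item[(i)] $\alpha_G(\mu)^2\le52\,\delta$.
\item[(ii)] There are $a\in\R^d$ and a set $A$ with $\mu(A)\ge e^{-C(\delta+1)}$ on which
\[
\log(\mu/\gamma_a)\le C(\delta+1)\qquad\text{and}\qquad|v-a|^2\le C(\delta+1).
\]
\end{itemize}
\end{teo}

Let $X,G,G'$ be independent, with $X$ of density $\mu$ and $G,G'$ standard Gaussian. Set $Y=X+G$ and $w(Y)=\E[v(X)|Y]$.

\begin{lemma}[Prediction]\label{lemma:pred}
$\E|v(X)-w(Y)|^2\le4\delta$.
\end{lemma}

\begin{proof}
Let $Y_s=X+\sqrt sG$ and $\Delta(s)=\E|v(X)-\E[v(X)|Y_s]|^2$. The function $\Delta$ is non-decreasing, since adding noise cannot improve the prediction. Write $v(X)=Y_s-(\nabla V(X)+\sqrt sG)$. Differentiating the convolution $\mu^s$ in the two possible ways gives
\[
\E[\nabla V(X)|Y_s]=-\nabla\log\mu^s(Y_s),\qquad \E[\sqrt sG|Y_s]=-s\nabla\log\mu^s(Y_s).
\]
Therefore $\Delta(s)=J(\mu)+sd-(1+s)^2J(\mu^s)$, and de Bruijn's identity becomes
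\[
h(\mu^s)=h(\mu)+\frac{J(\mu)-d}2\,\frac s{1+s}+\frac d2\log(1+s)-\frac12\int_0^s\frac{\Delta(u)}{(1+u)^2}\,du .
\]
Since $h(\mu^s)\ge\frac d2\log(2\pi es)$, letting $s\to\infty$ yields $\delta\ge\frac12\int_0^\infty\Delta(u)(1+u)^{-2}du\ge\Delta(1)/4$.
\end{proof}

Now let $Z=w(Y)+2G'$ and $a(Z)=\E[w(Y)|Z]$, and let $\mu_z$ be the conditional density of $X$ given $Z=z$.

\begin{lemma}[Localization]\label{lemma:loc}
One has
\[
\E\,\KL(\mu_Z|\mu)\le\tfrac32\delta,\qquad \E|v(X)-a(Z)|^2\le20\delta,\qquad \E\,\KL(\mu_Z|\gamma_{a(Z)})\le15\delta .
\]
\end{lemma}

\begin{proof}
Mutual information is the least average divergence from a reference law. Given $X$, we take as a reference the law of $v(X)+2G'$, and we get
\begin{equation}\label{cond}
I(G;Z|X)=I(Y;Z|X)\le\tfrac18\E|w(Y)-v(X)|^2\le\delta/2 .
\end{equation}
If $g$ is the density of $2G'$, the conditional density of $Z$ given $X=x$ is
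\[
\varphi(z|x)=\int\gamma(y-x)\,g(z-w(y))\,dy .
\]
Hence $\xi(x,z):=\nabla_x\log\varphi(z|x)=\E[G|X=x,Z=z]$. A law with mean $\xi$ has divergence at least $|\xi|^2/2$ from $\gamma$. So \eqref{cond} gives $\E|\xi(X,Z)|^2\le\delta$.

We have $\nabla\log\mu_z=-\nabla V+\xi(\cdot,z)$ and $\E[\xi(X,Z)|X]=0$. Thus
\[
\E J(\mu_Z)=J(\mu)+\E|\xi|^2,\qquad \E h(\mu_Z)=h(\mu)-I(X;Z).
\]
Applying \eqref{LS} to $\mu_z$ and averaging, we find $0\le\delta-I(X;Z)+\frac12\E|\xi|^2$. This is the first claim, because $I(X;Z)=\E\,\KL(\mu_Z|\mu)$. By the chain rule we also get
\[
I(Y;Z)=I(X;Z)+I(Y;Z|X)\le2\delta .
\]

The density of $Z/2=w(Y)/2+G'$ has entropy $\frac d2\log(2\pi e)+I(Y;Z)$. Its logarithmic gradient at $Z/2$ is $-\E[G'|Z]$, so its Fisher information is $d-\frac14\E|w(Y)-a(Z)|^2$. By \eqref{LS},
\[
\E|w(Y)-a(Z)|^2\le8\,I(Y;Z)\le16\delta.
\]
Since $\E[v(X)-w(Y)|Y,Z]=0$, Lemma \ref{lemma:pred} gives the second claim. Finally, by \eqref{LS} again,
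\[
\E\,\KL(\mu_Z|\gamma_{a(Z)})\le\tfrac12\E|v(X)-a(Z)+\xi(X,Z)|^2\le\tfrac12(\sqrt{20}+1)^2\delta\le15\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:LS}]
By the inequalities of Pinsker and Jensen,
\[
\alpha_G(\mu)\le\E\|\mu-\mu_Z\|_{L^1}+\E\|\mu_Z-\gamma_{a(Z)}\|_{L^1}\le(\sqrt3+\sqrt{30})\sqrt\delta,
\]
and $(\sqrt3+\sqrt{30})^2<52$. This proves (i).

For (ii), choose $z$ such that $\mu'=\mu_z$ and $a=a(z)$ satisfy
\[
\KL(\mu'|\mu)+\KL(\mu'|\gamma_a)+\int|v-a|^2\mu'\le37\delta,
\]
and set $\Theta=37\delta+1$. The negative parts of $\log(\mu'/\mu)$ and $\log(\mu'/\gamma_a)$ have $\mu'$-mean at most $1$. By Markov's inequality, each of the conditions
\[
\log(\mu'/\mu)\le8\Theta,\qquad\log(\mu'/\gamma_a)\le8\Theta,\qquad|v-a|^2\le8\Theta,\qquad\mu/\mu'\le8
\]
fails with $\mu'$-probability at most $1/8$. Let $A$ be the set where they all hold. Then $\mu(A)\ge e^{-8\Theta}/2$, and $\log(\mu/\gamma_a)\le8\Theta+\log8$ on $A$.
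\end{proof}

\section{The Gaussian Selection Principle}\label{sect:sel}

We prove the principle stated in the introduction by means of two lemmas. The first one selects the set $F$.

\begin{lemma}[Penalization]\label{lemma:pen}
Let $m(E)=1$, $D(E)\le D_0$, $K\ge2(D_0+2)$ and $n\ge4K+1$. There is a regular set $F$ with $m(F)=1$ such that
\begin{itemize}
\item[(i)] $D(F)\le D(E)+C(D_0)/K$ and $\alpha(F)\ge\alpha(E)-C(D_0)/K$;
\item[(ii)] the function $g=H-(n-1)$ satisfies $|g|\le2K$ on $\de^*F$;
\item[(iii)] the mean $\bar g$ of $g$ over $\de^*F$ satisfies $\bar g\le D(F)+8K^2/(n-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $u\in C_c^\infty(\R^n;[0,1])$ with $\int|u-\chi_E|\,dm\le K^{-2}$, and consider
\[
\mathcal F(A)=p(A)-n\,m(A)^{1-1/n}+K\int|\chi_A-u|\,dm .
\]
A minimizing sequence $(A_j)$ has bounded volumes and perimeters. Up to a subsequence, $A_j\to F_0$ locally and $m(A_j)\to m(F_0)+m_\infty$. Cut $A_j$ along large spheres, chosen by the coarea formula so that the sections are small, and apply the isoperimetric inequality to the outer pieces. This gives $\liminf_jp(A_j)\ge p(F_0)+n\,m_\infty^{1-1/n}$. Since $t^{1-1/n}$ is subadditive, $F_0$ is a minimizer.

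From $\mathcal F(F_0)\le\mathcal F(E)\le D(E)+1/K$ we get
\[
p(F_0)-n\,m(F_0)^{1-1/n}\le D(E)+\frac1K,\qquad m(F_0\difsim E)\le\frac{D_0+2}K\le\frac12 .
\]
As $|\chi_A-u|=\chi_A(1-2u)+u$, the set $F_0$ is regular, with $H=(n-1)m(F_0)^{-1/n}-K(1-2u)$. The set $F=m(F_0)^{-1/n}F_0$ then satisfies (i) and (ii).

For (iii), use Lemma \ref{lemma:HK} and the inequality $(1+t)^{-1}\le1-t+2t^2$, valid for $|t|\le1/2$:
\[
1\le\frac1n\int_{\de^*F}\frac{n-1}H\,dp\le\Big(1+\frac{D(F)}n\Big)\Big(1-\frac{\bar g}{n-1}+\frac{8K^2}{(n-1)^2}\Big).
\]
The claim follows from $(1+D(F)/n)^{-1}\ge1-D(F)/n$.
\end{proof}

Next we attach a family of densities to a bounded open set $F\ne\emptyset$. For $R>0$ let
\[
\rho=1+\dist(\cdot,F),\qquad \phi_R(t)=e^{-nt^2/(2R^2)},\qquad N_R=\int\phi_R(|x|)\,dm,
\]
\[
b_F(t)=\frac{m(\{\rho<t\})}{t^n},\qquad W_F(R)=\frac1{N_R}\int\phi_R(\rho)\,dm .
\]
Consider the probability densities, with respect to $m$,
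\[
\mu_R=\frac{\phi_R(\rho)}{W_F(R)N_R},\qquad \gamma_{R,z}=\frac{\phi_R(|\cdot-z|)}{N_R}.
\]
The dilation $x\mapsto\sqrt n\,x/R$ carries $\gamma_{R,z}$ to a translate of $\gamma$, and $\mu_R$ to an admissible density $\hat\mu_R$.

\begin{lemma}[Choice of the scale]\label{lemma:scale}\
\begin{itemize}
\item[(i)] $W_F(R)=\E\,b_F(RT_n)$, where $T_n\geq 0$ and $nT_n^2$ is a $\chi^2$ variable with $n+2$ degrees of freedom.
\item[(ii)] If $0<R_1<R_2$, there is $R\in(R_1,R_2)$ such that
\[
\dLS(\hat\mu_R)\le\frac{R_2\log W_F(R_2)-R_1\log W_F(R_1)}{R_2-R_1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By the layer-cake formula, $W_F(R)$ is the mean of $b_F$ with respect to the weight $-\phi_R'(t)t^n$. This weight is proportional to the density of $RT_n$, whence (i).

Let $\bar V=\int\frac{n\rho^2}{2R^2}\,\mu_R\,dm$. Since $|\nabla\rho|\le1$,
\[
J(\hat\mu_R)\le2\bar V,\qquad h(\hat\mu_R)=\bar V+\log W_F(R)+\frac n2\log(2\pi).
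\]
Moreover $R\,(\log W_F)'(R)=2\bar V-n$. By \eqref{LS}, $\dLS(\hat\mu_R)\le(R\log W_F)'(R)$, and (ii) follows from the mean value theorem.
\end{proof}

\begin{proof}[Proof of the Gaussian Selection Principle]
(i) Let $m(E)=1$. Fix $K$ large and then $\e$ small, and let $F$ be given by Lemma \ref{lemma:pen}. Below, $o(1)$ tends to $0$ as $n\to\infty$, uniformly in $E$, for fixed $D_0,K,\e$.

For $t>1$ put $\tau=1-1/t$. Then
\[
\Big(1+\frac{(t-1)H}{n-1}\Big)_+^{n-1}=t^{n-1}\Big(1+\frac{\tau g}{n-1}\Big)_+^{n-1}\le t^{n-1}e^{\tau g}.
\]
By Hoeffding's lemma, the mean of $e^{\tau g}$ over $\de^*F$ is at most $e^{\tau\bar g+2K^2\tau^2}$. So the Brunn--Minkowski inequality, \eqref{HKout} and Lemma \ref{lemma:pen} give
\[
1\le b_F(t)\le\Big(1+\frac{D(F)}n\Big)\exp\Big(\Big(D(F)+\frac{8K^2}{n-1}\Big)\tau+2K^2\tau^2\Big)\qquad(t>1).
\]
Take $R_1=1+\e^2$ and $R_2=1+\e$. The function $b_F$ is uniformly bounded, and $T_n\to1$ in probability. Hence, uniformly for $R\in[R_1,R_2]$,
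\begin{equation}\label{W}
o(1)\le\log W_F(R)\le D(F)(1-1/R)+2K^2(1-1/R)^2+o(1).
\end{equation}
By Lemma \ref{lemma:scale}, some $R\in(R_1,R_2)$ satisfies
\begin{equation}\label{sel1}
\dLS(\hat\mu_R)\le\frac{D(F)+2K^2\e}{1-\e}+o(1).
\end{equation}

To estimate the asymmetry, fix $z$ and let $F'=F\cup B(z,1)$. Then $m(F')\ge\lambda:=1+\alpha(F)/2$. By the Brunn--Minkowski and the arithmetic-geometric mean inequalities,
\[
b_{F'}(t)\ge\Big(\frac{\lambda^{1/n}+t-1}t\Big)^n\ge\lambda^{1/t}\qquad(t>1).
\]
Thus $W_{F'}(R)\ge\lambda-2\e+o(1)$, uniformly in $z$. On the other hand,
\[
\phi_R(1+\dist(x,F'))\le\max\{\phi_R(\rho(x)),\phi_R(|x-z|)\}.
\]
Using $|s-t|=2\max\{s,t\}-s-t$, we obtain
\[
\int|W_F(R)\mu_R-\gamma_{R,z}|\,dm\ge2W_{F'}(R)-W_F(R)-1 .
\]
By \eqref{W} it follows that
\begin{equation}\label{sel2}
\alpha_G(\hat\mu_R)\ge\alpha(F)-4\e-2|W_F(R)-1|+o(1)\ge\alpha(F)-C(D_0,K)\,\e+o(1).
\end{equation}
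Now (i) follows from \eqref{sel1}, \eqref{sel2} and Lemma \ref{lemma:pen}(i), on choosing $K$, $\e$ and $n_0$ in this order.

(ii) Let $\mu=e^{-V}$ be admissible on $\R^d$. Set $N=n-d$ and $c_n=n^{d/2}\omega_n/\omega_N$, so that $c_n\to(2\pi)^{d/2}$. Define
\[
r=(c_n\mu)^{1/N},\qquad E_n=\{(x/\sqrt n,\,y)\in\R^d\times\R^N:\ |y|<r(x)\}.
\]
Then $m(E_n)=1$, and the area formula gives
\[
p(E_n)=N\int\frac\mu r\sqrt{1+\frac{n r^2|\nabla V|^2}{N^2}}\,dx\le N\int\frac\mu r\,dx+\frac n{2N}\int r|\nabla V|^2\mu\,dx .
\]
Here $r\to1$ boundedly and $N(1/r-1)\to V-\frac d2\log(2\pi)$. Admissibility allows dominated convergence, and we get $\limsup_nD(E_n)\le\dLS(\mu)$.

Push $m$ forward by $\sqrt n$ times the projection on $\R^d$. Its restriction to $E_n$ becomes $\mu$. Its restriction to $B(z,1)$ becomes a translate of a density $f_n$ which tends to $\gamma$ pointwise, hence in $L^1$. Therefore $\alpha(E_n)\ge\alpha_G(\mu)-\|f_n-\gamma\|_{L^1}$.
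\end{proof}

\section{A dimension-free estimate of Fuglede type}\label{sect:Fug}

The next theorem deals with the small asymmetry regime. The point is that its threshold $a_0$ does not depend on $n$.

\begin{teo}\label{teo:local}
For every $\eta>0$ there are $a_0>0$ and $n_0$ such that, if $n\ge n_0$, $m(E)=1$ and $\alpha(E)<a_0$, then
\[
D(E)\ge\Big(\frac12-\eta\Big)\alpha(E)^2\qquad\text{and}\qquad\beta(E)\le nD(E).
\]
\end{teo}

It suffices to prove this with $O(\eta)$ in place of $\eta$, for $\eta<1/10$ small and $n\ge1/\eta$. We use the coordinates $\theta=x/|x|$ and $y=r^k$, where $r=|x|$ and $k=(n-1)/2$. Put
\[
M(y)=\frac nk\,yr,\qquad\Gamma(y)=2ny|r-1|,\qquad \nu_r=\nu\cdot\theta,\qquad\nu_T=\nu-\nu_r\theta .
\]
Then $dm=M\,dy\,d\sigma$, and \eqref{beta} gives, for $m(E)=1$,
\begin{equation}\label{Dbeta}
D(E)=\beta(E,0)-\int_{E\difsim B}\Gamma\,dy\,d\sigma .
\end{equation}
Almost every ray from the origin meets $\de E$ transversally at finitely many points. By the area formula, for bounded Borel $f$,
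\begin{equation}\label{area}
\int_{\de E}f\,|\nu_r|\,dp=n\int_{\de B}\ \sum_{x\in\de E,\ x/|x|=\theta}f(x)\,y(x)^2\,d\sigma(\theta).
\end{equation}
We write $\beta[U]=\int_{\de E\cap U}(1-\nu_r)\,dp$ and introduce the regions
\[
S=\{|y-1|<\eta\},\qquad S'=\{|y-1|<\eta+\eta^2\},\qquad \Omega=\{y>1/2,\ |y-1|>\eta\}.
\]
Finally we set
\[
u(\theta)=\int_{1-\eta}^{1+\eta}(\chi_E-\chi_B)\,M\,dy,\qquad\bar u=\int u\,d\sigma,
\]
so that $|u|\le C\eta$. We denote by $\|\cdot\|$ the norm of $L^2(\sigma)$.

\begin{lemma}[The thin shell]\label{lemma:shell}
If $\int u\,\theta\,d\sigma=0$, then $\beta[S]\ge(1-O(\eta))\|u-\bar u\|^2$.
\end{lemma}

\begin{proof}
Solve $\Delta\psi=u-\bar u$ on the sphere. The right-hand side has no harmonics of degree $0$ or $1$, so $\|\nabla\psi\|^2\le\|u-\bar u\|^2/(2n)$. The heat semigroup $P_t$ of the sphere satisfies the reverse Poincar\'e inequality \cite[Section 4.7]{BGL}
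\[
|\nabla P_tu|^2\le\frac{n-2}{e^{2(n-2)t}-1}\,\|u\|_\infty^2 .
\]
Integrating its square root in $t$ gives $|\nabla\psi|\le C\|u\|_\infty\le C\eta$.

The field $\zeta=r\nabla\psi(\theta)$ is tangent to the spheres centered at $0$, and its divergence is $u(\theta)-\bar u$. By the divergence theorem, applied after smoothing $\psi$,
\[
\int_{\de E\cap S}\zeta\cdot\nu\,dp=\int_{E\cap S}(u-\bar u)\,dm=\|u-\bar u\|^2 .
\]
Since $|\nu_T|^2=(1-\nu_r)(1+\nu_r)$, we have
\[
2\zeta\cdot\nu\le(1-\nu_r)+|\zeta|^2(1+\nu_r)=(1+|\zeta|^2)(1-\nu_r)+2|\zeta|^2\nu_r .
\]
Along a ray the signs of $\nu_r$ alternate, and an alternating sum of increasing positive numbers does not exceed the largest of them. So \eqref{area} gives
\[
\int_{\de E\cap S}|\zeta|^2\nu_r\,dp\le(1+O(\eta))\,n\|\nabla\psi\|^2\le\Big(\frac12+O(\eta)\Big)\|u-\bar u\|^2 .
\]
Altogether, $2\|u-\bar u\|^2\le(1+O(\eta))\big(\beta[S]+\|u-\bar u\|^2\big)$.
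\end{proof}

\begin{lemma}[Radial shifts]\label{lemma:shift}
Let $L>0$ and $\Xi(t)=2nt\,(e^{L/k}t^{1/k}-1)$. If $m(E\difsim B)\le e^{-4L}$, then
\[
\beta[\Omega]\ge\int_{(E\difsim B)\cap\Omega}\Xi(|y-1|-\eta)\,dy\,d\sigma .
\]
\end{lemma}

\begin{proof}
Let $\Omega'$ be one of the two components of $\Omega$. Let $A$ be the image of $(E\difsim B)\cap\Omega'$ under the map $(y,\theta)\mapsto(t,\theta)$, where $t=|y-1|-\eta$. In both cases $\ell:=t/y\le1$. Since $M$ is increasing, $m(A)\le e^{-4L}$.

The map multiplies lengths along spheres by $\ell^{1/k}$, and radial lengths by $\ell^{1/k-1}$. Hence it sends the vector area element $\nu\,dp$ of $\de E\cap\Omega'$ to the outer area element $(\ell^2\nu_r\theta\pm\ell\nu_T)\,dp$ of $\de A$. The rest of $\de^*A$ lies on a sphere where the normal is $\theta$, and does not contribute to $\beta(A,0)$. Moreover
\[
\sqrt{\ell^4\nu_r^2+\ell^2(1-\nu_r^2)}-\ell^2\nu_r\le1-\nu_r,
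\]
because, after moving $\ell^2\nu_r$ to the right and squaring, this becomes $\ell^2(1-\nu_r)^2\le(1-\nu_r)^2$. Thus $\beta[\Omega']\ge\beta(A,0)$.

As $4k\ge n$, the isoperimetric inequality gives $p(A)\ge(n-1)e^{L/k}m(A)$. By \eqref{beta},
\[
\beta(A,0)\ge(n-1)\int_A\Big(e^{L/k}-\frac1{|x|}\Big)dm=\int_A\Xi(t)\,dt\,d\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:local}]
\emph{Step 1: choice of the center.} Let $f(r)$ be the continuous function equal to $1$ for $y\le1-\eta$, to $0$ for $y\ge1+\eta$, and affine in $r$ in between. The function $z\mapsto\int_Ef(|x-z|)\,dm$ is of class $C^1$, and we translate $E$ so that its maximum is at $z=0$. The vanishing of the gradient means that $\int u\,\theta\,d\sigma=0$. Comparison with an optimal center for $\alpha(E)$ gives
\[
\int_{E\difsim B}|f-f(1)|\,dm=\int_Bf\,dm-\int_Ef\,dm\le\alpha(E)/2 .
\]
For $\tau<\eta$, the set $\{|y-1|\le\tau\}$ has measure at most $C\tau$, and $|f-f(1)|\ge c\tau$ outside it. Taking $\tau=\sqrt{a_0}$ we get $m(E\difsim B)\le C\sqrt{a_0}$.

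\emph{Step 2: choice of the parameters.} Let $K\geq 1$ be an absolute constant, to be fixed in Step 4. Assume $n\ge K/\eta$, and put $q=1-K/n$ and $t=|y-1|-\eta$. We claim that, for $L$ large in terms of $\eta$ and $K$ only,
\begin{itemize}
\item[(a)] $q\,\Xi(t)\ge\Gamma(y)+M(y)$ for $y\ge1+\eta+\eta^2$;
\item[(b)] $q\,\Xi(t)\ge\Gamma(y)+M(y)+6$ for $1/2\le y\le1-\eta-\eta^2$;
\item[(c)] the negative part of $\Xi$ has integral at most $\eta^3$.
\end{itemize}
Claims (b) and (c) follow from $\Xi(t)\ge\frac{2n}k\,t(L+\log t)$, since $4\le2n/k\le8$ and $\Gamma+M\le C$ on $[1/2,1]$.

For (a), let $\varphi(s)=ks(s^{1/k}-1)$. This function is convex, and
\[
\varphi'(y)=r+k(r-1)\le r(1+\log y)\le ry .
\]
Hence $\varphi(y)\le\varphi(t)+2ry$. Also $y/t\le3\eta^{-2}$, so $ry\le9\eta^{-4}t^{1+1/k}$. It follows that
\[
\Gamma(y)+M(y)=\frac{2n}k\Big(\varphi(y)+\frac{ry}2\Big)\le\frac{2n}k\big(\varphi(t)+27\eta^{-4}t^{1+1/k}\big).
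\]
On the other hand, $\Xi(t)\ge\frac{2n}k(\varphi(t)+Lt^{1+1/k})$ and $\varphi(t)\le kt^{1+1/k}$. As $q\ge1/2$,
\[
q\,\Xi(t)\ge\frac{2n}k\Big(\varphi(t)+\frac{L-K}2\,t^{1+1/k}\Big).
\]
So (a) holds if $L\ge K+54\eta^{-4}$. We fix such an $L$, and then $a_0$ so small that $m(E\difsim B)\le\min\{\eta,e^{-4L}\}$.

\emph{Step 3: estimates along the rays.} Call \emph{entry point} a point of $\de E$ where $\nu_r<0$. Let $\mathcal N$ be the set of directions whose ray has an entry point with $1/2\le y\le2$. Let $y_*(\theta)$ be the coordinate of the last entry point with $y<1/2$, and $y_*=0$ if there is none. At entry points $1-\nu_r\ge2|\nu_r|$, so \eqref{area} gives
\begin{equation}\label{entry}
\sigma(\mathcal N)\le\frac2n\,\beta(E,0),\qquad q\,\beta[\{y<1/2\}]\ge n\int y_*^2\,d\sigma .
\end{equation}
Let $X_\theta$ be the set of the values of $y$ for which $(y,\theta)\in E\difsim B$. Regarding $\Omega$ and $S'$ as sets of values of $y$, define
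\[
\Phi(\theta)=ny_*^2+\int_{X_\theta\cap\Omega}q\,\Xi(t)\,dy-\int_{X_\theta}\Gamma\,dy-\int_{X_\theta\setminus S'}M\,dy .
\]
By (a), (b), (c) and the identities $\int_0^1\Gamma\,dy=\int_0^1M\,dy=1$, we always have $\Phi\ge-C$. We claim that
\begin{equation}\label{ray}
\Phi(\theta)\ge-\Big(\frac12+O(\eta)\Big)u(\theta)^2\qquad\text{for }\theta\notin\mathcal N.
\end{equation}
For such $\theta$, the section of $E$ in the range $1/2<y<2$ is an interval $(1/2,\bar y)$, with $1/2\le \bar y\le2$.

Consider first the contribution of $S'$. There $M=2+O(\eta)$ and $\Gamma=(4+O(\eta))|y-1|$. If $\tau=\min\{|\bar y-1|,\eta\}$, then
\[
|u|=(2+O(\eta))\tau,\qquad\int_{X_\theta\cap S'}\Gamma\,dy=(2+O(\eta))\tau^2 .
\]
The set $X_\theta$ meets $S'\setminus S$ only if $|u|\ge\eta$. In that case, by (c), the term with $\Xi$ contributes at least $-\eta^3\ge-\eta u^2$. So the contribution of $S'$ is at least the right-hand side of \eqref{ray}.

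The contribution of $\Omega\setminus S'$ is non-negative by (a) and (b). There remains the integral of $\Gamma+M$ over $X_\theta\cap(0,1/2)$. If $\bar y=1/2$, this integral is at most $2$, and it is compensated by the term $6$ in (b), which is integrated over a length greater than $1/3$. If $\bar y>1/2$, then $X_\theta\cap(0,1/2)\subset(0,y_*]$. There $\Gamma+M\le2ny$, so the integral is at most $ny_*^2$. This proves \eqref{ray}.

\emph{Step 4: conclusion.} Let $m'=m((E\difsim B)\setminus S')$. Adding Lemmas \ref{lemma:shell} and \ref{lemma:shift} to \eqref{entry}, and using the bounds on $\Phi$, we get
\begin{equation}\label{sum}
q\,\beta(E,0)-\int_{E\difsim B}\Gamma\,dy\,d\sigma\ge\Big(\frac12-O(\eta)\Big)\|u\|^2-\bar u^2+m'-C\sigma(\mathcal N).
\end{equation}
The description of the rays in Step 3 also gives
\begin{equation}\label{masses}
\begin{gathered}
m((E\difsim B)\cap S)\le\|u\|+C\sigma(\mathcal N),\\
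m((E\difsim B)\setminus S)\le m'+C\|u\|^2+C\sigma(\mathcal N).
\end{gathered}
\end{equation}
Since $m(E)=m(B)$, we have $|\bar u|\le m((E\difsim B)\setminus S)\le\eta$. Therefore
\[
\bar u^2\le\eta\big(m'+C\|u\|^2+C\sigma(\mathcal N)\big).
\]
By \eqref{Dbeta}, \eqref{entry} and \eqref{sum},
\[
D(E)\ge\Big(\frac12-O(\eta)\Big)\|u\|^2+\frac{m'}2+\frac{K-C}n\,\beta(E,0),
\]
where $C$ does not depend on $K$. We fix $K=C+1$, and obtain $\beta(E)\le nD(E)$. Moreover, \eqref{entry} and \eqref{masses} now yield
\[
\alpha(E)\le m(E\difsim B)\le\sqrt{(2+O(\eta))D(E)}+CD(E).
\]
If $D(E)\ge\alpha(E)^2$ there is nothing more to prove. Otherwise $CD(E)\le\eta\,\alpha(E)$ for small $a_0$, and the first inequality of the theorem follows.
\end{proof}

\section{Two applications}\label{sect:app}

We first combine the previous results to study the best constant. We then adapt the selection argument to large deficits.

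\subsection{The best constant in high dimension}

\begin{proof}[Proof of Theorem \ref{teo:A}]
Theorem \ref{teo:LS}(i) gives $\kappa\ge1/52$. For the upper bound take $d=1$ and
\[
\mu(x)=\frac1{4\sqrt{2\pi}}\exp\Big(-\frac12\dist(x,I)^2\Big),
\]
where $I$ is an interval of length $3\sqrt{2\pi}$. Then $J(\mu)=\frac14$ and $h(\mu)=\log(4\sqrt{2\pi})+\frac18$. Hence $\dLS(\mu)=\log4-\frac34<0.6363$. Since $\mu\le(4\sqrt{2\pi})^{-1}$,
\[
\alpha_G(\mu)\ge2\int_{-5/3}^{5/3}\Big(\gamma(x)-\frac1{4\sqrt{2\pi}}\Big)dx>2\,(0.904-0.3325)=1.143 .
\]
Thus $\kappa<0.6363/1.143^2<0.49$.

Part (ii) of the Gaussian Selection Principle gives $\limsup_nnC_n\le\kappa$. Suppose that, along a sequence of dimensions tending to infinity, there are sets $E_n$ with $m(E_n)=1$ and $D(E_n)/\alpha(E_n)^2\to\kappa'<\kappa$. We may assume that $\alpha(E_n)\to a$, so that $D(E_n)\to\kappa'a^2$. If $a>0$, part (i) of the principle and the definition of $\kappa$ give $\kappa'a^2\ge\kappa a^2$. If $a=0$, Theorem \ref{teo:local} gives $\kappa'\ge1/2>\kappa$. Both conclusions are impossible, so $nC_n\to\kappa$.

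The last assertion follows by using \eqref{QII} for the finitely many remaining dimensions.
\end{proof}

\begin{corol}\label{cor}
For all large $n$ one has $C_n<Q(B)$, and there is a set $E\subset\R^n$ with $\alpha(E)>0$ and $\defP(E)=C_n\alpha(E)^2$.
\end{corol}

\begin{proof}
For large $n$ we have $nC_n<0.49$. By Theorem \ref{teo:local}, $n\,\defP\ge0.495\,\alpha^2$ on sets with $\alpha<a_0$. So the infimum in \eqref{QII} can be restricted to $\{\alpha\ge a_0\}$. For $a_0\in(0,1)$, the quotient $\defP/\alpha^2$ attains its minimum on this class by \cite[Theorem 3.1]{CL13}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:C}]
We have to show that $\beta(E)\le CnD(E)$ when $m(E)=1$. Let $a_0,n_0$ be given by Theorem \ref{teo:local} for $\eta=1/4$. For $n<n_0$ we use \cite{FJ}. For $n\ge n_0$ and $\alpha(E)<a_0$ we use Theorem \ref{teo:local}. If $\alpha(E)\ge a_0$, then $D(E)\ge ca_0^2$ by Theorem \ref{teo:A}, and $\beta(E)\le n+D(E)\le CnD(E)$.

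For optimality, take two balls of measure $1/2$ and let their distance tend to infinity. Then $D(E)=n(2^{1/n}-1)\le1$, while $\beta(E)\to2^{1/n}n/2$ by \eqref{beta}.
\end{proof}

\subsection{The whole range of the asymmetry}

When the deficit is large we select, up to a small error, a subset of $E$. Its mean curvature is bounded only from above, and this is enough.

\begin{prop}\label{prop:large}
If $m(E)=1$ and $D(E)+1\le cn$, then $1-\alpha(E)/2\ge e^{-C(D(E)+1)}$.
\end{prop}

\begin{proof}
\emph{Step 1: selection.} Set $\lambda=p(E)+1$ and $L=2D(E)+5$, and fix $\e\in(0,1/2)$. Choose a bounded open set $E'\supset\overline E$ with $m(E'\setminus E)\le\e$. Choose a smooth function $g$ with values in $[-2\lambda/\e,\lambda]$, equal to $\lambda$ on $E$ and to $-2\lambda/\e$ outside $E'$.

By compactness and lower semicontinuity, $p(A)-\int_Ag\,dm$ has a minimizer $F_0$. It is regular, with $H=g\le\lambda$. Comparison with $E$ shows that the minimum is negative. Hence
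\[
m(F_0)>0,\qquad p(F_0)\le\lambda\,m(F_0),\qquad m(F_0\setminus E)\le2\e .
\]
The set $F=\frac\lambda{n-1}F_0$ has $H\le n-1$, and for every ball $U$
\begin{equation}\label{inward}
p(F)\le(n-1)\,m(F),\qquad p(F)\le p(F\setminus U)+(n-1)\,m(F\cap U).
\end{equation}
The first inequality and the isoperimetric inequality give $m(F)\ge1$. Also $m(F)\le2(\frac\lambda{n-1})^n\le e^L$.

\emph{Step 2: finding a center.} By the Brunn--Minkowski inequality, \eqref{HKout} and \eqref{inward}, we have $1\le b_F(t)\le m(F)$ for $t>1$. Lemma \ref{lemma:scale} gives $1/2\le W_F\le e^L$ on $[2,3]$, and then some $R\in(2,3)$ with $\dLS(\hat\mu_R)\le4L$.

We apply Theorem \ref{teo:LS}(ii) to $\hat\mu_R$ and undo the dilation. Note that
\[
\log\frac{\mu_R}{\gamma_{R,z}}=\frac{n(|x-z|^2-\rho^2)}{2R^2}-\log W_F(R).
\]
We obtain a point $z$ and a set $A$, of $\mu_R$-probability at least $e^{-CL}$, on which
\[
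|x-z|^2-\rho^2\le CL/n,\qquad|\xi|^2\le CL/n,\qquad\text{where }\xi=x-\rho\nabla\rho-z .
\]
For $x\in A\cap F$ we have $\xi=x-z$. For almost every $x\in A\setminus\overline F$ we have $\nabla\rho=\nu(\pi(x))$ and $\xi=\pi(x)-\nu-z$. The identity $|x-z|^2=\rho^2+2\rho\,\nu\cdot\xi+|\xi|^2$ shows that $\nu\cdot\xi\le CL/n$. Therefore
\[
|\pi(x)-z|^2=1+2\nu\cdot\xi+|\xi|^2\le1+CL/n .
\]
Thus $x$, or respectively $\pi(x)$, lies in $U=B(z,r_0)$, with $r_0=1+CL/n$. Since $N_R\ge\phi_R(R)R^n\ge1$, we have $\mu_R\le2$. Using \eqref{HKout} outside $F$, we get
\begin{equation}\label{near}
e^{-CL}\le2\,m(F\cap U)+\frac2n\,p(F;U).
\end{equation}

\emph{Step 3: back to $E$.} Let $f(r)=m(F\cap B(z,r))$. By \eqref{inward}, for almost every $r$,
\[
p(F;B(z,r))\le f'(r)+(n-1)f(r).
\]
Integrating from $r_0$ to $r_1=r_0+1/n$ gives $p(F;U)\le2nf(r_1)$. So $f(r_1)\ge e^{-CL}$ by \eqref{near}. The dilation from $F$ back to $F_0$ shrinks balls, and it reduces volumes by a factor at most $e^L$. Taking $\e$ small, we find a ball of radius $r_1$, which we may center at $0$, such that $m(E\cap B(0,r_1))\ge e^{-CL}$.

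Let $s=\sqrt{r_1^2-1}$. If $c$ is small, then $s\le1/2$ and $n\ge16$. Suppose that $0<|x|<r_1$, $|\theta|=1$ and $\theta\cdot x\ge s|x|$. Then
\[
|x-s\theta|^2\le|x|^2+s^2-2|x|s^2/r_1<1,
\]
because the middle term is convex in $|x|$, and equals $s^2$ at $|x|=0$ and $1$ at $|x|=r_1$. The density of $\theta_1$ under $\sigma$ is at least $c\sqrt n\,(1-t^2)^{n/2}$. Integrating it over $[s,s+n^{-1/2}]$ gives $\sigma(\{\theta_1\ge s\})\ge ce^{-Cns^2}\ge e^{-CL}$. Hence the mean over $\theta$ of $m(E\cap B(s\theta,1))$ is at least $e^{-CL}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:B}]
Let $m(E)=1$, and write $D=D(E)$, $\delta=\defP(E)$ and $\alpha=\alpha(E)$. We use $1-\alpha^2/4\ge1-\alpha/2$, and $e^{-D}\ge(1+\delta)^{-2n}$ for $\delta\le1$.

By Theorem \ref{teo:A}, there is an absolute $d_0\in(0,1)$ such that $1-\alpha^2/4\ge e^{-CD}$ if $D\le d_0$. By Proposition \ref{prop:large}, the same bound holds if $d_0\le D\le cn-1$. In both cases \eqref{whole} follows.

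In the remaining case $\delta$ is larger than a positive absolute constant, and we use an averaging argument of Lieb \cite{Lieb}. Let $E_z=E\cap B(z,1)$. By Fubini's theorem,
\[
\int m(E_z)\,dm(z)=1,\qquad\int p(E_z)\,dm(z)\le p(E)+n=n(2+\delta).
\]
Moreover $p(E_z)\ge n\,m(E_z)^{1-1/n}\ge n(1-\alpha/2)^{-1/n}m(E_z)$. Thus
\[
1-\alpha/2\ge(2+\delta)^{-n}\ge(1+\delta)^{-Cn}.
\]

We turn to the converse. For $1\le\lambda\le2$, let $E$ be the ellipsoid with semi-axes $\lambda,1/\lambda,1,\dots,1$. By the Cauchy--Schwarz inequality,
\[
1+\defP(E)=\int\big(\lambda^{-2}\theta_1^2+\lambda^2\theta_2^2+\theta_3^2+\dots+\theta_n^2\big)^{1/2}d\sigma\le\Big(1+\frac{(\lambda-1/\lambda)^2}n\Big)^{1/2},
\]
so $D(E)\le2(\lambda-1)^2$. The density of $\sqrt n\,x_1$ for a uniform point of $B$ is even, unimodal, and at least $c$ on $[-1,1]$. The corresponding density for $E$ is its dilation by $\lambda$. Comparing the measures of $E$ and $B(z,1)$ in the slab $\{\sqrt n\,|x_1-z_1|\le1\}$, we get $\alpha(E)\ge c(\lambda-1)$. This proves the claim for $a\le c$.

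For $a>c$, take $j=\lceil(1-a/2)^{-1}\rceil$ balls of measure $1/j$, far from each other. Their union $E$ has $\alpha(E)=2(1-1/j)\ge a$, and
\[
(1+\defP(E))^n=j\le\frac4{1-a^2/4}\le(1-a^2/4)^{-C}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} E.~Acerbi, N.~Fusco, and M.~Morini, \emph{Minimality via second variation for a nonlocal isoperimetric problem}, Comm. Math. Phys., 322 (2013).

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{Barron} A.~R. Barron, \emph{Entropy and the central limit theorem}, Ann. Probab., 14 (1986).

\bibitem{Beck} W.~Beckner, \emph{Geometric asymptotics and the logarithmic Sobolev inequality}, Forum Math., 11 (1999).

\bibitem{BCH} C.~Bianchini, G.~Croce, and A.~Henrot, \emph{On the quantitative isoperimetric inequality in the plane}, ESAIM Control Optim. Calc. Var., 23 (2017).

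\bibitem{CL12} M.~Cicalese and G.~P. Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal., 206 (2012).

\bibitem{CL13} M.~Cicalese and G.~P. Leonardi, \emph{Best constants for the isoperimetric inequality in quantitative form}, J. Eur. Math. Soc., 15 (2013); arXiv:1101.0169.

\bibitem{DEFFL} J.~Dolbeault, M.~J. Esteban, A.~Figalli, R.~L. Frank, and M.~Loss, \emph{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence}, Camb. J. Math., 13 (2025).

\bibitem{EM} A.~El Alaoui and A.~Montanari, \emph{An information-theoretic view of stochastic localization}, IEEE Trans. Inform. Theory, 68 (2022).

\bibitem{Eldan} R.~Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal., 23 (2013).

\bibitem{ELS} R.~Eldan, J.~Lehec, and Y.~Shenfeld, \emph{Stability of the logarithmic Sobolev inequality via the F\"ollmer process}, Ann. Inst. Henri Poincar\'e Probab. Stat., 56 (2020).

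\bibitem{FiMP} A.~Figalli, F.~Maggi, and A.~Pratelli, \emph{A mass transportation approach to quantitative isoperimetric inequalities}, Invent. Math., 182 (2010).

\bibitem{Fug} B.~Fuglede, \emph{Stability in the isoperimetric problem for convex or nearly spherical domains in $\R^n$}, Trans. Amer. Math. Soc., 314 (1989).

\bibitem{FJ} N.~Fusco and V.~Julin, \emph{A strong form of the quantitative isoperimetric inequality}, Calc. Var. Partial Differential Equations, 50 (2014).

\bibitem{FMP} N.~Fusco, F.~Maggi, and A.~Pratelli, \emph{The sharp quantitative isoperimetric inequality}, Ann. of Math., 168 (2008).

\bibitem{Giusti} E.~Giusti, \emph{Minimal Surfaces and Functions of Bounded Variation}, Birkh\"auser, 1984.

\bibitem{Gross} L.~Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math., 97 (1975).

\bibitem{Hall} R.~R. Hall, \emph{A quantitative isoperimetric inequality in $n$-dimensional space}, J. Reine Angew. Math., 428 (1992).

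\bibitem{HK} E.~Heintze and H.~Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup., 11 (1978).

\bibitem{HL} S.~Hensel and T.~Laux, \emph{The quantitative isoperimetric inequality: a calibration argument}, arXiv:2606.17172 (2026).

\bibitem{KM} A.~V. Kolesnikov and E.~Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc., 277 (2022).

\bibitem{LNP} M.~Ledoux, I.~Nourdin, and G.~Peccati, \emph{A Stein deficit for the logarithmic Sobolev inequality}, Sci. China Math., 60 (2017).

\bibitem{Lieb} E.~H. Lieb, \emph{On the lowest eigenvalue of the Laplacian for the intersection of two domains}, Invent. Math., 74 (1983).

\bibitem{Maggi} F.~Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{Segal} A.~Segal, \emph{Remark on stability of Brunn--Minkowski and isoperimetric inequalities for convex bodies}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2050, Springer, 2012.

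\end{thebibliography}

\end{document}
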